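\documentclass{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\D{\mathcal D}\def\O{\mathcal O}\def\C{\mathcal C}\def\F{\mathcal F}
\def\G{\mathcal G}\def\N{\mathcal N}\def\Y{\mathcal Y}\def\U{\mathcal U}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}\def\AA{\mathbb A}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\tg{\widetilde{\mathfrak g}}
\def\quot{/\!\!/}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}\DeclareMathOperator{\Ext}{Ext}
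\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kn}{Kn}\DeclareMathOperator{\ms}{ms}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Derived equivalences of GIT quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a faithful representation with trivial determinant of a connected reductive group $G$. We prove that the GIT quotient stacks $X^{ss,\ell}/G$ attached to generic characters $\ell$ are all derived equivalent, linearly over $k[X]^G$. It follows that the generic phases of a Calabi--Yau gauged linear sigma model have equivalent categories of graded matrix factorizations.

For quasi-symmetric $X$ this was proved by Halpern-Leistner and Sam, using the weight polytopes of \v Spenko and Van den Bergh. We make no symmetry assumption. The equivalences are built from toric ones, with the help of differential operators on the flag variety.
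\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
We work over $k=\CC$, and $\D(\Y)$ denotes the bounded derived category of coherent sheaves on a smooth stack $\Y$. Let $G$ be a connected reductive group with maximal torus $T$. A representation $X$ of $G$ is \emph{unimodular} if $\det X$ is trivial. A real character $\ell\in X(G)_\RR$ defines a semistable locus $X^{ss,\ell}$.

\begin{definition}
The character $\ell$ is \emph{generic} if it lies in no proper subspace of $X(T)_\RR$ spanned by weights of $X$.
\end{definition}

For generic $\ell$ the stack $X^{ss,\ell}/G$ is smooth, Deligne--Mumford and proper over $X\quot G$. If $X$ is unimodular, its canonical bundle is trivial. The conjectures of Bondal--Orlov and Kawamata \cite{BO,Kaw} suggest that its derived category does not depend on $\ell$. We prove this.

\begin{theorem}\label{main}
Let $X$ be a faithful unimodular representation of a connected reductive group $G$, and let $\ell,\ell'\in X(G)_\RR$ be generic. Then there is a $k[X]^G$-linear equivalence
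\[
\D(X^{ss,\ell}/G)\cong\D(X^{ss,\ell'}/G).
\]
It may be chosen equivariant for any given torus $A\subset\GL(X)$ commuting with $G$.
\end{theorem}

Linearity and equivariance allow us to turn on a potential (see \S\ref{sec:kn}).

\begin{corollary}
Let $0\ne w\in k[X]^G$ have positive weight for a linear $G_m$-action commuting with $G$. Then the idempotent completed category of graded matrix factorizations of $w$ on $X^{ss,\ell}/G$ is, up to equivalence, the same for all generic $\ell$.
\end{corollary}

\begin{remark}
Genericity is the hypothesis used in \cite{HLS}. It can be achieved for connected quivers with an indivisible dimension vector. It can also be achieved for framed quivers with additional odd symmetric powers at two-dimensional vertices, where the quotients are in general orbifolds. It is a real restriction, however: we prove nothing about quotients with strictly semistable points, and nothing about flips.
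\end{remark}

\subsection{The quasi-symmetric case}
A representation is quasi-symmetric if its weights add up to zero on every line through the origin. For such $X$, \v Spenko and Van den Bergh construct non-commutative resolutions of $X\quot G$ from the weights in one half of a zonotope \cite{SVdB1}. In \cite{SVdB2} they exhibit these as the main part of a semi-orthogonal decomposition of $\D(X/G)$. Halpern-Leistner and Sam identify this part with $\D(X^{ss,\ell}/G)$ for every generic $\ell$ \cite{HLS}, which gives Theorem~\ref{main} in the quasi-symmetric case.

For other representations the main part in \cite{SVdB2} comes from the whole zonotope, and is in general too large to be crepant. By \cite{HL}, each $\D(X^{ss,\ell}/G)$ is still a semi-orthogonal component of $\D(X/G)$. Theorem~\ref{main} says that these Calabi--Yau components are all equivalent.

For tori the equivalences are well known, since one may cross one wall of rank one at a time \cite{Kaw,HHP,BFK,HL}. For non-abelian groups there are usually too few characters to do so. Individual non-abelian models have been treated by finding windows for them; see \cite{DS,EHKR,KRS}.

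\subsection{The method}
We pass to $X\times\tg$, where $\tg$ is the Grothendieck--Springer resolution. The parameter space then becomes all of $X(T)_\CC$, the affine braid group acts, and $\D(X^{ss,\ell}/G)$ can be recovered from a common eigenspace of that action. So we look for an equivalence commuting with certain braids.

In \S\ref{sec:toric} we attach equivalences between toric quotients to paths avoiding the GKZ discriminant. Such an action is predicted by mirror symmetry; see \cite{Kite,HZ,SVdB3,BHH} for related results. We use it as a tool, and include a proof because we need a version compatible with \'etale slices. The proof combines the coherent-constructible correspondence \cite{FLTZ,Kuw} with Tamarkin's interleavings \cite{GS,AI}.

The toric equivalences take care of the fibres of $X\times\tg$ over regular elements of the Cartan algebra. In \S\ref{sec:one} we extend them across the general point of each root hyperplane. This does not reach the fibre over $0$, which is where $X^{ss,\ell}/G$ lives.

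We therefore quantize $\tg$ to twisted differential operators $D_\lambda$ on $G/B$ (\S\ref{sec:quant}). For large general $\lambda$ these are small deformations of the fibres we understand. For integral $\lambda$ they are Morita equivalent to $D_0$, which still sees $X^{ss,\ell}/G$. In \S\ref{sec:proof} a topological argument supplies a path which makes use of both facts.

\section{Preliminaries}
Categories are idempotent complete pretriangulated DG-categories. Functors are derived, and are identified with their kernels. The lemmas in this section also hold equivariantly for a torus, with the same proofs.

\subsection{Linear functors}
\begin{lemma}\label{linear}
Let $R$ be a commutative $k$-algebra and let $\Phi$ be a functor between $R$-linear categories with $\Ext^{<0}(\Phi,\Phi)=0$. If the two maps $R\to\Ext^0(\Phi,\Phi)$ agree, then $\Phi$ has a unique $R$-linear structure.
\end{lemma}
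\begin{proof}
Such a structure is a factorization of $R\otimes R\to\REnd(\Phi)$ through $R$. We may replace the target by its connective cover, which is the ordinary ring $\Ext^0(\Phi,\Phi)$.
\end{proof}

\subsection{Extensions of equivalences}
Let $\Y,\Y'$ be smooth separated Deligne--Mumford stacks over a scheme $S$. Let $U\subset S$ be an open subset whose preimages have complements of codimension $\ge c\ge2$. If $\Phi:\D(\Y)\to\D(\Y')$ is an $S$-linear equivalence, then
\begin{equation}\label{hartogs}
\Ext^i(\Phi,\Phi)\to\Ext^i(\Phi_U,\Phi_U)\quad
\begin{cases}\text{is bijective for }i\le c-2,\\ \text{is injective for }i=c-1.\end{cases}
\end{equation}
Indeed, we may assume $\Phi=\mathrm{id}$. The fibre of the restriction map is then
$\RHom(\Delta_*\O,\Delta_*R\Gamma_{\Y-\Y_U}\O)$, which lives in degrees $\ge c$. Similarly $\Ext^{<0}(\Phi,\Phi)=0$. The same statements hold for kernels relative to a base over which $\Y$ and $\Y'$ are smooth.

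Given $b:\D(\Y_U)\cong\D(\Y'_U)$, we say that $\Phi$ \emph{extends} $b$ if it comes with an isomorphism $\Phi_U\cong b$. If $b$ is the identity, we call $\Phi$ \emph{normalized}.

\begin{lemma}\label{rigid}
\begin{enumerate}
\item Two extensions of $b$ which are isomorphic as functors are uniquely isomorphic as extensions. Isomorphism classes of extensions form an \'etale sheaf on $S$.
\item Suppose that $\Y,\Y'$ are proper over $S$. Let $S\to C$ be a map to a smooth variety over which they are smooth, with the codimension condition holding in every fibre. If two extensions agree near $s\in S$ in the fibre through $s$, then they agree near $s$ in $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (1) is \eqref{hartogs} for $i=0$. It makes the cocycle condition automatic, and kernels without negative self-extensions glue.

In (2), the isomorphism lifts to every infinitesimal neighbourhood of the fibre, by \eqref{hartogs} for $i=0,1$. By the theorem on formal functions there is a morphism near $s$ which is invertible on the fibre. It is then invertible near $s$.
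\end{proof}

\subsection{Kn\"orrer reduction}\label{sec:kn}
Let $w$ be a function on $\Y$ of positive weight for a $G_m$-action. The graded singularity category of $w=0$, or equivalently the category of graded matrix factorizations, depends only on the graded $k[w]$-linear category $\D(\Y)$. Indeed, coherent complexes on $w=0$ are the $k[w]$-linear functors $\Perf k\to\D(\Y)$ \cite{Pre}. After idempotent completion it depends only on a neighbourhood of the critical locus.

Suppose that such a neighbourhood is the total space of $E\oplus E^*$ over $\Y_0$, that $w$ is the pairing, and that $G_m$ scales $E^*$. Then pulling back to $E$ and pushing forward identifies $\D(\Y_0)$ with the singularity category \cite{Isik}. So a graded $k[w]$-linear equivalence $\Phi$ between two such stacks induces an equivalence $\Kn(\Phi)$ between their critical loci.

We apply this to $X\oplus E\oplus E^*$ with $E=(X\oplus\g)^{\oplus m}$ and $m\gg0$. Generic characters remain generic. To see this, suppose that $\ell$ is spanned by weights and roots killed by some $\lambda\neq0$. Averaging over the Weyl group of the centralizer of $\lambda$ shows that $\ell$ is already spanned by weights killed by $\lambda$.

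Thus \emph{in proving Theorem~\ref{main} we may and will assume the following.}
\begin{enumerate}
\item[(H1)] The set of weights of $X$ is stable under $-1$ and contains the roots, and all multiplicities are large.
\item[(H2)] The set $X^\circ$ of points with closed orbit and trivial stabilizer has complement of codimension $\ge3$.
\end{enumerate}
For (H2), note that a point outside $X^\circ$ is fixed by some $g\ne1$ or has a limit under a non-trivial one-parameter subgroup. These conditions have codimension $\ge m-\dim G$.

We put $R=k[X]^G$ and $U=X^\circ/G\subset\Spec R$. We also assume that $A$ contains the scalars.

\subsection{Cancellation}
Let $H$ be a finite dimensional DG-algebra with $H^{<0}=H^1=0$ and $H^0=k$. Write $\iota=-\otimes H:\D(\Y)\to\D(\Y)\otimes\Perf H$.

\begin{lemma}\label{cancel}
If $\Phi:\D(\Y)\otimes\Perf H\to\D(\Y')\otimes\Perf H$ is an equivalence, then $\Phi\iota\cong\iota K$ for a functor $K$, unique up to isomorphism. Moreover $K$ is an equivalence.
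\end{lemma}
\begin{proof}
Put $N=\Phi\iota$. Necessarily $K=N\otimes_Hk$. The complex $\REnd(K)$ is bounded below, as $\Y$ is smooth. Both $\REnd_H(N)$ and $\RHom(K,N)$ have finite filtrations with quotients $\REnd(K)\otimes H^p[-p]$.

Since $H^1=0$, the lowest cohomology group of $\REnd(K)$ survives in $\REnd_H(N)\cong\REnd_H(\iota)$. The latter lives in degrees $\ge0$, so $\Ext^{<0}(K,K)=0$. The obstructions to lifting $\mathrm{id}_K$ to a map $K\to N$ lie in $\Ext^{1-p}(K,K)\otimes H^p$ with $p\ge2$, so they vanish. The resulting map $\iota K\to N$ is invertible after applying $-\otimes_Hk$, and hence invertible. The same construction for $\Phi^{-1}$ gives an inverse of $K$.
\end{proof}

\section{The toric case}\label{sec:toric}
\subsection{Statement}
Let $V$ be a faithful unimodular representation of a torus $T$, with coordinates $x_1,\dots,x_n$ of weights $\beta_1,\dots,\beta_n$. Put
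\[
\Sigma=\Bigl\{\sum a_j\beta_j\Bigm| |a_j|<1/4\Bigr\}.
\]
We call $V$ \emph{good} if $\Sigma+X(T)=X(T)_\RR$ and $V-V^\circ$ has codimension $\ge2$.

Let $Q=\ker(\ZZ^n\to X(T))$, which contains $\mathbf1=(1,\dots,1)$. Let $v_j\in Q^*$ be the coordinate functionals and let $P$ be their convex hull. For $t\in X(T)_\CC$ put
\[
F_t=\Bigl\{z\in(\CC^*)^n\Bigm| -\sum\beta_j\log z_j\equiv t \bmod 2\pi iX(T)\Bigr\}.
\]
The \emph{discriminant} $\nabla(V)$ is the set of $t$ for which $\sum z_jv_j=0$ for some non-zero $z$ in the closure $\bar F_t\subset\CC^n$. It is the preimage of the algebraic hypersurface in $X(T)_\CC/2\pi iX(T)$ defined by the principal $A$-determinant \cite{GKZ}.

Explicitly, $t\in\nabla(V)$ if and only if there is $0\ne\sigma\in\operatorname{Lie}T$ such that
\begin{equation}\label{horn}
t\equiv-\sum_{\beta_j(\sigma)\ne0}\beta_j\log\beta_j(\sigma)\mod 2\pi iX(T)+\sum_{\beta_j(\sigma)=0}\CC\beta_j,
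\end{equation}
and the weights vanishing on $\sigma$ satisfy a linear relation with all coefficients positive. The last condition is automatic if the set of weights is stable under $-1$.

We call $t$ \emph{deep} if $\re t$ is sufficiently far from all hyperplanes spanned by weights. We then put $V_t=V^{ss,\re t}/T$.

\begin{theorem}\label{toric}
To each path $\gamma$ outside $\nabla(V)$, with deep ends $t,t'$, one can attach a $k[V]^T$-linear equivalence $\Phi_\gamma:\D(V_t)\to\D(V_{t'})$. Up to isomorphism it is homotopy invariant and compatible with composition, and it is the identity for a path of deep points. Moreover:
\begin{enumerate}
\item The construction is invariant under isomorphisms of $(T,\{\beta_j\})$. The functor $\Phi_{\gamma+2\pi i\chi}$ is the conjugate of $\Phi_\gamma$ by $\O(\chi)\otimes-$.
\item If $\chi\in\im\gamma(s)/2\pi+\Sigma$ for all $s$, then $\Phi_\gamma\O(\chi)\cong\O(\chi)$. If $V$ is good, then every $\Phi_\gamma$ is normalized over $V^\circ/T$.
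\item Let $\rho\in X(T)_\RR$. For $x$ with closed orbit in $V^{ss,\rho}$, let $I$ be its support, $D$ the identity component of its stabilizer, and $V_x$ the $D$-representation with coordinates $(x_j)_{j\notin I}$. Let $\gamma$ be a path with deep ends such that $\gamma|_D$ avoids $\nabla(V_x)$ for all such $x$. Then for $N\gg0$ the path $\gamma+N\rho$ avoids $\nabla(V)$, and pullback to the \'etale chart $(V_x/D)\times G_m^{I'}$ intertwines $\Phi_{\gamma+N\rho}$ with $\Phi_{\gamma|_D}\boxtimes\mathrm{id}$.
\end{enumerate}
\end{theorem}

In (3), $I'\subset I$ is chosen so that $(\beta_j)_{j\in I-I'}$ is a basis of the span of $(\beta_j)_{j\in I}$. The chart is given by $x_j=1$ for $j\in I-I'$.

\subsection{Sheaves on the mirror torus}
For $\theta=\im t/2\pi$ let $\Theta$ be the set of $\phi\in(\RR/\ZZ)^n$ with $\sum\phi_j\beta_j\equiv-\theta$ modulo $X(T)$. This is a torsor under $Q_\RR/Q$. We identify these torsors for different $\theta$ by a linear splitting.

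Put $J=\Theta\times\{\xi\in Q_\RR^*\mid\la\xi,\mathbf1\ra=1\}$, an open subset of the cosphere bundle. We consider complexes of sheaves $\F$ on $\Theta$ whose microsupport, away from the zero section, is the cone over a compact set $\ms(\F)\subset J$. Signs are chosen so that $k_{]0,\infty[}$ has microsupport in $\xi\ge0$.

Write $\F\{a\}=\F(\,\cdot+a\mathbf1)$. There are canonical maps $\F\to\F\{a\}$ for $a\ge0$ \cite{GS}. We write $\F\sim_a\G$ if there are maps $\F\to\G\{a\}$ and $\G\to\F\{a\}$ whose two composites are the canonical ones.

A subset of $J$ is \emph{$\delta$-thin} if it is disjoint from its translates by $a\mathbf1$ for $\delta<a<1-\delta$. We always take $\delta\le1/100$. We need four facts.

\begin{enumerate}
\item[(S1)] If $\ms(\F)\cup\ms(\G)$ is $\delta$-thin, then $\RHom(\F,\G\{a\})$ is constant for $\delta<a<1-\delta$, by the microlocal Morse lemma \cite[\S5.4]{KS}. If $\delta=0$ this includes $a=0$, as $\F=\varinjlim_{a\to0^+}\F\{-a\}$. So if $\F\sim_a\G$ for one $a<1/4$, then this holds for all $a>\delta$, and we write $\F\sim\G$. Within a fixed thin set this is an equivalence relation.
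\item[(S2)] A compactly supported contact isotopy of $J$ carries $\F$ through a family $\F_s$ and moves $\ms(\F)$ accordingly \cite{GKS}. One has $\F_s\sim_{C|s-s'|}\F_{s'}$ for some constant $C$ \cite{GS,AI}. Hence $\F\sim\F_s$ as long as the microsupports stay in one thin set.
\item[(S3)] Suppose that $\F\sim\F_j$ for all $j$, and that $\ms(\F_j)$ eventually lies in every neighbourhood of a compact $0$-thin set $K$, all within one thin set. Then $\F\sim\G$ for some $\G$ with $\ms(\G)\subset K$. Indeed, by (S1) we may pass to a subsequence with $\F_j\sim_{2^{-j}}\F_{j+1}$, and we take $\G=\varinjlim\F_j\{-2^{1-j}\}$. This is the completeness argument of \cite{AI}.
\item[(S4)] For $m\in Q_\RR$, convolution with $k_{\RR_{>0}m}[1]$ is left adjoint to the inclusion of the sheaves microsupported in $\la m,\xi\ra\ge0$. It can enlarge the microsupport only where $\la m,\xi\ra=0$, and there only within the closure of its translates by $\RR m$ \cite{GS}.
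\end{enumerate}

\subsection{Shrinking the microsupport}
By the moment map of the toric variety $\bar F_t$, for each $\xi\in P$ there is a unique vector $r=(|z_j|)_j$ with $z\in\bar F_t$ and $\sum r_jv_j=\xi$. Fix a Euclidean metric, and extend $r$ to all $\xi$ by nearest point projection onto $P$. Put
\[
w_t(\phi,\xi)=\sum_j r_j(\xi)e^{2\pi i\phi_j}.
\]
This is continuous in $(t,\phi,\xi)$. Let $\mathcal S_t$ be the class of sheaves with $\ms(\F)$ in the thin set $\{w_t\ne0,\ |\arg w_t|<\pi/100\}$.

Let $\kappa(t)$ be the minimum of $|\sum z_j|$ over the $z\in\bar F_t$ such that
\begin{equation}\label{crit}
\sum|z_j|=1,\qquad \sum z_jv_j=\Bigl(\sum z_j\Bigr)\sum|z_j|v_j .
\end{equation}
The function $\kappa$ is lower semicontinuous, and it is positive exactly outside $\nabla(V)$.

\begin{lemma}\label{shrink}
Let $0<\kappa<\kappa(t)$, and consider the compact $0$-thin set $K_t=\{\xi\in P,\ w_t\in[\kappa,1]\}$. For every $\F\in\mathcal S_t$ there is $\G\sim\F$ with $\ms(\G)\subset K_t$.
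\end{lemma}
\begin{proof}
The vector $u=(\log|z_j|)_j$, for $z\in F_t$, ranges over an affine space under $Q_\RR$. Choose an origin and let $\bar u$ be the image of $u$ in $Q_\RR/\RR\mathbf1$. For $\epsilon>0$ put
\[
W=\sum z_j,\qquad\psi=e^{\epsilon|\bar u|^2/2}\sum|z_j|.
\]
Then $\psi$ is a K\"ahler potential on $F_t$, homogeneous of degree one. The map $(\arg z/2\pi,d\psi)$ identifies $F_t$ with the symplectic cone over $J$, and
\[
\xi=\frac{\sum|z_j|v_j}{\sum|z_j|}+\epsilon\bar u .
\]
As $\epsilon\to0$, the first summand converges to the point of $P$ nearest to $\xi$. So $W/\sum|z_j|\to w_t$, uniformly on compact subsets of $J$. Thus for small $\epsilon$ the set $\ms(\F)$ lies in the thin set $|\arg W|<\pi/100$.

The gradient flow of $\re W$ is the Hamiltonian flow of $\im W$. It is homogeneous, so it gives a contact flow on $J$, and it preserves this thin set. The gradient of $\psi$ is the Euler field, which has square length $\psi$. By the Cauchy--Schwarz inequality $h=\re W/\psi$ increases along the flow. It increases strictly unless
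\begin{equation}\label{stat}
\im W=0,\qquad\sum z_jv_j=W\xi .
\end{equation}
The sets $\{h\ge c\}\subset J$ are compact for $c>0$.

We claim that, for small $\epsilon$, every solution of \eqref{stat} with $h>0$ has $h>\kappa$. Granting this, the flow carries $\ms(\F)$ into $\{h\ge\kappa\}$. Moreover $\arg W$ tends to $0$, since $\re W$ grows exponentially while $\im W$ is constant. On $\{h\ge\kappa\}$ the quantity $\epsilon|\bar u|^2$ is bounded, so $\xi$ is within $O(\sqrt\epsilon)$ of $P$. Letting $\epsilon\to0$, the lemma follows from (S2) and (S3).

To prove the claim, take a sequence of solutions with $\epsilon\to0$. Normalize them by $\sum|z_j|=1$ and assume that they converge to $y\in\bar F_t$.

Suppose first that $\sum y_j=0$. Then $\sum y_jv_j\ne0$, as $t\notin\nabla(V)$. So $\epsilon\bar u\to\infty$, and $\sum y_jv_j$ is a non-zero multiple of a limit $\nu$ of $\bar u/|\bar u|$. But $\la v_j,\nu\ra$ is constant on the support of $y$, so $\sum y_jv_j$ is orthogonal to $\nu$. This is a contradiction.

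Hence $\sum y_j\ne0$. Pairing \eqref{stat} with $\bar u$ gives
\[
\epsilon|\bar u|^2=\sum_j(z_j/W-|z_j|)(\log|z_j|-c_j),
\]
where $(c_j)$ is the chosen origin. The right hand side is bounded. So $\epsilon\bar u\to0$, and $y$ satisfies \eqref{crit}. On the support of $y$ the numbers $\log|y_j|-c_j$ depend linearly on $v_j$. By \eqref{crit} the right hand side therefore tends to $0$. Thus $h\to|\sum y_j|\ge\kappa(t)$.
\end{proof}

\subsection{Proof of Theorem~\ref{toric}}
\subsubsection*{The local system}
Let $\C_t$ be the category of sheaves with $\ms(\F)\subset K_t$. By Lemma~\ref{shrink} and (S1) it does not depend on $\kappa$. Let $q_t$ be the functor $\{-1/10\}$ followed by the left adjoint of the inclusion of $\C_t$. If $\F\in\mathcal S_t$ and $\F\sim\G\in\C_t$, then $q_t\F\cong\G$ by (S1).

For $t'$ near $t$ we have $\C_t\subset\mathcal S_{t'}$. For three nearby points and $\F\in\C_{t''}$, the natural maps
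\[
q_{t'}\F\leftarrow q_{t'}(\F\{-1/10\})\to q_{t'}q_t\F
\]
are isomorphisms. So the $\C_t$ form a local system of categories outside $\nabla(V)$. By this we always mean a representation of the fundamental groupoid by isomorphism classes of equivalences.

\subsubsection*{Deep points}
A deep $t$ determines a triangulation of $P$. Let $\Lambda$ be the set of $(\phi,\xi)$ such that $\xi\in P$ and $\phi_j=0$ for the vertices $v_j$ of the smallest simplex containing $\xi$.

As the depth of $t$ grows, $r$ converges uniformly to the barycentric coordinates. A solution of \eqref{crit} supported on a simplex has $|\sum z_j|=1$. So $\kappa(t)\to1$, and we may let $K_t$ approach $\Lambda$. By Lemma~\ref{shrink} and (S3), every object of $\C_t$ is $\sim$ to a sheaf with $\ms(\F)\subset\Lambda$. Hence $q_t$ identifies the category of such sheaves with $\C_t$.

A quasi-coherent complex $E$ on $V_t$ defines a sheaf on $\RR^n/Q$. Its stalk on $\prod_j\,]m_j,m_j+1]$ is $\RHom(\O(-\sum m_j\beta_j),E)$, and its transition maps are the $x_j$. Restrict this sheaf to the slice $\sum\phi_j\beta_j=-\theta$, which is $\Theta$.

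For $\theta=0$ this is the coherent-constructible correspondence. It is an equivalence from quasi-coherent complexes to sheaves with $\ms(\F)\subset\Lambda$ \cite{FLTZ,Kuw}. The transition maps show that the restrictions to nearby slices are $\sim$ to each other. So at deep points the local system is identified with the constant one with fibre the quasi-coherent complexes on $V_t$.

Parallel transport on compact objects defines $\Phi_\gamma$, and (1) is clear. An invariant monomial $x^m$ acts on every sheaf with microsupport over $P$, through the canonical map $\F\to\F(\,\cdot+m)=\F$. This action commutes with the $q_t$. So $\Phi_\gamma$ is $k[V]^T$-linear by Lemma~\ref{linear}.

\subsubsection*{Proof of (2)}
On the cube $\prod_j\,]m_j+1/4,m_j+3/4[$ we have $\re w_t<0$. So sheaves in $\mathcal S_t$ are locally constant there, and parallel transport preserves their stalk. This cube meets the slice exactly when $\chi=-\sum m_j\beta_j$ lies in $\theta+\Sigma$. At deep points the stalk is corepresented by $\O(\chi)$. This proves the first assertion.

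Any point outside $\nabla(V)$ can be joined to a deep point by a path whose imaginary part is almost constant. So the fundamental groupoid is generated by paths of this kind with deep ends. If $V$ is good, each of these fixes a line bundle. Over $V^\circ/T$ a linear autoequivalence which fixes a line bundle is the identity.

\subsubsection*{Proof of (3)}
The polytopes $P_x=\operatorname{conv}(v_j)_{j\notin I}$ are the cells of the regular subdivision of $P$ defined by $\rho$. As $N\to\infty$, the variety $\bar F_{t+N\rho}$ degenerates to the union of the corresponding varieties for the $V_x$ \cite{GKZ}. Hence $w_{t+N\rho}$ converges uniformly, for $t$ in a compact set, to a function which over $P_x$ is the function $w_{t|_D}$ of $V_x$.

Solutions of \eqref{crit} converge to solutions for some $V_x$. So $\kappa$ is bounded below on $\gamma+N\rho$ for $N\gg0$. In particular this path avoids $\nabla(V)$, and parallel transport along it may be computed with a subdivision independent of $N$.

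Write $P_x$ as an intersection of half spaces and apply the functors (S4). The resulting sheaves have microsupport over $P_x$, so they are locally constant in the variables $(\phi_j)_{j\in I}$. Fixing $(\phi_j)_{j\in I'}$ gives a finite cover of the mirror torus of $V_x$. Restrict to this cover and push forward, remembering the monodromy in the fixed variables.

This defines a functor $\pi$ which commutes with the translations $\{a\}$. At deep points $\pi$ is pullback to the chart, since the left adjoint just constructed inverts the $x_j$ with $j\in I$.

By (S4), a point $(\phi,\xi)$ of the microsupport is only moved in directions orthogonal to the face of $P_x$ containing $\xi$. This does not change the limit function. So for $N\gg0$ the functor $\pi$ sends $\C_{t+N\rho}$ into $\mathcal S_{t|_D}$. As it preserves $\sim$, it intertwines the two parallel transports. \qed

\subsection{Stabilizers which are tori}
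Let $Y$ be a unimodular representation of a connected reductive group $H$. Let $Y'\subset Y^{ss,\rho}$ be the preimage of an open subset of $Y^{ss,\rho}\quot H$. We call $Y'$ \emph{toral} if, for every $y$ with closed orbit in $Y'$, the identity component $D$ of $H_y$ is a torus and the slice $N_y$ is a good $D$-representation.

In that case let $\nabla(Y')\subset X(H)_\CC$ be the union of the preimages of the finitely many $\nabla(N_y)$. A point of $X(H)_\CC$ is deep if all its restrictions are. It then defines a GIT quotient stack $Y'_t$ over $Y'\quot H$.

\begin{proposition}\label{glue}
Let $Y'$ be toral and let $\gamma$ be a path outside $\nabla(Y')$ with deep ends. There is a unique normalized $Y'\quot H$-linear equivalence $\Phi_\gamma:\D(Y'_t)\to\D(Y'_{t'})$ which is $\Phi_{\gamma|_D}$ on every Luna slice. It is equivariant for any torus acting on $Y'$ and commuting with $H$. It is compatible with homotopy, composition and translation, as in Theorem~\ref{toric}.

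If $Y''=(Y')^{ss,\rho'}$ is toral and $\gamma$ avoids $\nabla(Y'')$, then the functor of $\gamma$ for $Y''$ is the functor of $\gamma+N\rho'$ for $Y'$, for $N\gg0$.
\end{proposition}
\begin{proof}
Let $S$ be a Luna slice at $y$, with a strongly \'etale map $f:S\to N_y$ \cite{Luna}. Put $\Phi=\Phi_{\gamma|_D}$. We show that near $y$ the functor $f^*\Phi$ does not depend on $f$.

The linear $D$-automorphisms $g$ of $N_y$ such that $g^*\Phi\cong\Phi$ near $0$ form a subgroup of a connected group. By Lemma~\ref{rigid}(2) this subgroup contains a neighbourhood of $1$. So it is everything, and in particular it contains the scalars.

Now let $f,f'$ have the same differential. They extend to the deformation of $S$ to the normal cone at $y$, and they agree on the special fibre. By Lemma~\ref{rigid}(2), the two pullbacks of $\Phi$ agree near $y$ in a general fibre. Rescaling gives $f^*\Phi\cong f'^*\Phi$ near $y$.

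Adding a coordinate of weight zero replaces $\Phi$ by $\Phi\boxtimes\mathrm{id}$ near $0$. Indeed, the new functor is constant in that coordinate near $0$ by Lemma~\ref{rigid}(2), and Theorem~\ref{toric}(3) with $\rho=0$ computes it where the coordinate is non-zero. The same part of Theorem~\ref{toric} now shows that $f^*\Phi$ has the prescribed form at the closed orbits near $y$ as well.

By Theorem~\ref{toric}(1) it is invariant under $H_y/D$. By Lemma~\ref{rigid}(1) the local functors therefore descend and glue. If a torus $A$ acts, the two pullbacks to $A\times Y'$ have the same local description, so they are uniquely isomorphic. This gives the equivariance. The remaining assertions are checked on slices.
\end{proof}

\begin{example}\label{conifold}
Let $G_m\subset\GL_2$ act on $k^2\oplus(k^2)^*$. The two quotients $Z_\pm$ are the small resolutions $\pi$ of the conifold. Here $\nabla=2\pi i\ZZ$ and $\Sigma=\,]-1,1[$. A path crossing between $2\pi im$ and $2\pi i(m+1)$ fixes the tilting bundle $\O(m)\oplus\O(m+1)$. So the $\Phi_\gamma$ are the usual \emph{window functors}.

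A suitably oriented loop around $0$ gives the spherical twist in $\O_{\PP^1}(-1)$. This twist shifts $\O_{\PP^1}(-1)$ by $[-2]$ and does not change $\pi_*$.
\end{example}

\section{Crossing one root hyperplane}\label{sec:one}
\subsection{Statement}
We return to $(G,X)$ and choose a Borel subgroup $B\supset T$. Let $\nabla$ be the discriminant of $X$ as a $T$-representation. Let $\Omega\subset X(T)_\CC$ be the complement of $\nabla$ and of the \emph{root hyperplanes} $\la\check\alpha,t\ra\in2\pi i\ZZ$.

For generic $\ell$ we say that $t$ is \emph{near $\ell$} if $t=C\ell+t'$ with $C$ large compared to $1+|\re t'|$. If moreover $\re t'$ is strictly dominant, we call $t$ a \emph{base point} for $\ell$.

Let $\alpha$ be a positive root and let $L\supset T$ be the Levi subgroup with roots $\pm\alpha$. It acts on $Z_+$ through $\PGL_2$. The pairing $q:Z_+\to\AA^1$ makes $Z_+$ the Grothendieck--Springer resolution for $\mathfrak{sl}_2$, and $q^{-1}(G_m)=L/T\times G_m$. Put
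\[
\Y^T_\ell=X^{T\text{-}ss,\ell}/T,\qquad\Y^\alpha_\ell=(X\times Z_+)^{ss,\ell}/L .
\]
Here and below, semistability on a resolution is pulled back from its affinization. Over $q\ne0$ we have $\Y^\alpha_\ell=\Y^T_\ell\times G_m$.

\begin{proposition}\label{wall}
To each path $\gamma$ in $\Omega$ between base points for $\ell$ and $\ell'$ one can attach $R$-linear $A$-equivariant equivalences
\[
\Psi_\gamma:\D(\Y^T_\ell)\to\D(\Y^T_{\ell'}),\qquad
\Psi^\alpha_\gamma:\D(\Y^\alpha_\ell)\to\D(\Y^\alpha_{\ell'})\quad(\alpha>0).
\]
They are compatible with homotopy, composition and translation by $2\pi iX(T)$, and they have the following properties.
\begin{enumerate}
\item $\Psi^\alpha_\gamma$ is $k[q]$-linear, and equals $\Psi_\gamma\boxtimes\mathrm{id}$ over $q\ne0$.
\item Over $U$ the functor $\Psi^\alpha_\gamma$ is the window functor of $\la\check\alpha,\gamma\ra$ on the factor $Z_+$. If $\gamma$ stays near $\ell$, this holds everywhere.
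\end{enumerate}
\end{proposition}

By (H1) and \eqref{horn}, the $T$-representation $X^\sharp=X\oplus\g/\mathfrak t\oplus(\g/\mathfrak t)^*$ also has discriminant $\nabla$. We define $\Psi_\gamma$ as the Kn\"orrer reduction of its functor $\Phi_\gamma$. It remains to construct $\Psi^\alpha_\gamma$.

\subsection{Three copies of the conifold}
Let $H$ be the fibre product of $L$ and three copies of $\GL_2$ over $\PGL_2$. It is an extension of $L$ by $G_m^3$, and it acts on
\[
Y=X'\oplus(k^2\oplus(k^2)^*)^{\oplus3},\qquad X'=X\oplus\g/\mathfrak l\oplus(\g/\mathfrak l)^* .
\]
Write elements of $X(H)_\CC$ as $t=t_0+\sum\eta_j\det_j/2$, with $t_0\in X(L)_\CC$ and $\eta\in\CC^3$. For each $e\in\{\pm1\}^3$ the torus $T$ lifts to $H$, fixing one basis vector in each $k^2$. The corresponding restriction map is
\[
p_e(t)=t_0+\Bigl(\sum e_j\eta_j\Bigr)\alpha/2 .
\]
Let $\Omega_H$ be the complement of the hypersurfaces
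\begin{equation}\label{hyp}
p_e^{-1}(\nabla),\qquad \eta_j\in2\pi i\ZZ .
\end{equation}
To these we attach the linear forms $\sum e_j\eta_j$ and $\eta_j$ respectively. These forms cut $\RR^3$ into a fan.

Let $\Omega_0\subset X(L)_\CC$ be the complement of the discriminant of $X$ for the identity component of $\ker\alpha$. Then $\Omega_H\subset\Omega_0\times\CC^3$. For a cone $c\ne0$ of the fan, let $\Omega_c$ be obtained from $\Omega_0\times\CC^3$ by deleting only those hypersurfaces \eqref{hyp} whose form vanishes on $c$.

\begin{lemma}\label{slices}
If $\rho=(0,\rho_1,\rho_2,\rho_3)$ lies in the relative interior of $c\ne0$, then $Y^{ss,\rho}$ is toral and its discriminant does not meet $\Omega_c$.
\end{lemma}
\begin{proof}
If $\rho_j\ne0$, a semistable point has a non-zero vector or covector in the $j$th copy. So the image of its stabilizer in $\PGL_2$ is solvable. For a closed orbit the stabilizer is also reductive, so its identity component $D$ is a torus.

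The slice is good. Indeed, by (H1) the weights of $X$ suffice for the characters of the image of $D$ in $L$. Modulo these, each conifold contributes an interval of length $2$ to $\Sigma$. The codimension condition is inherited from $Y$.

Let $\sigma\in\operatorname{Lie}D$ be as in \eqref{horn} for the slice. Let $D_\sigma$ be the identity component of the common kernel of the weights of $Y$ which vanish on $\sigma$. Then $D_\sigma\subset D$, the congruence \eqref{horn} is a condition on $t|_{D_\sigma}$, and $\rho|_{D_\sigma}=0$.

If no weight of the $j$th conifold vanishes on $\sigma$, then $D_\sigma$ contains the $j$th $G_m$. Hence $\eta_j\in2\pi i\ZZ$ and $\rho_j=0$.

Otherwise $D_\sigma$ lies in one of the lifts of $T$. There each conifold contributes a pair of weights $\pm\alpha$, and passing to the slice removes one such pair. So the non-zero weights are those of $X^\sharp$, and $p_e(t)\in\nabla$. If $\alpha(\sigma)=0$, then $t_0\notin\Omega_0$. If $\alpha(\sigma)\neq0$, then $\sum e_j\rho_j=0$.
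\end{proof}

Deep points exist because $\ell$ is generic. So Proposition~\ref{glue} gives a local system on each $\Omega_c$, whose monodromy is normalized and $k[Y]^H$-linear.

By Theorem~\ref{toric}(3) with $\rho=\pm\alpha$, the set $\nabla\cap(t_0+\CC\alpha)$ has bounded real part, locally uniformly in $t_0\in\Omega_0$. So the fibres of $\Omega_H\to\Omega_0$ are complements of periodic hyperplane arrangements in $\CC^3$, finite modulo the periods.

Consider the \emph{end} of $\Omega_H$, where $|\re\eta|$ is large compared to $t_0$. It is covered by pieces indexed by the cones $c\ne0$, the piece for $c$ being a far translate of $\Omega_c$. By the last assertion of Proposition~\ref{glue}, the local systems glue to one on the end.

\begin{lemma}\label{extend}
This local system extends uniquely to $\Omega_H$. Over $X^\circ$, and over the locus $q_1\neq0$ defined by the first conifold, the extension is given by Proposition~\ref{glue}. If $t_0$ is near $\ell$ and $|\re\eta|$ is small compared to $|\re t_0|$, it is given by the window functors of the three conifolds.
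\end{lemma}
\begin{proof}
Outside a hypersurface in $\Omega_0$ the arrangements have constant combinatorial type. There both $\Omega_H$ and its end are fibre bundles. By Lemma~\ref{lefschetz} below they have the same fundamental group, so the local system extends uniquely over this open set. The monodromy around the deleted hypersurface can be computed in $\Omega_c=\Omega_0\times\CC^3$ for an open cone $c$, so it is trivial.

The two open subsets of $Y$ in the statement are toral for $\rho=0$. Their discriminants miss $\Omega_H$ by the computation in Lemma~\ref{slices}. The resulting local systems agree with ours on the end, and hence everywhere.

Finally let $t_0=C\ell+t'_0$, with $t'_0$ general and $C\gg0$. The locus $Y^{ss,\ell+\rho}$ is toral for every $\rho\in\RR^3$. For $\rho=0$ this holds because $\ell$ is generic, so that the connected stabilizers lie in $G_m^3$. The discriminants of these loci meet the fibre over $t_0$ in a periodic arrangement. Delete small tubes around it, and call the result $F'$.

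By Proposition~\ref{glue} and Theorem~\ref{toric}(3), $F'$ lies in $\Omega_H$ and carries a local system glued from those of the $Y^{ss,\ell+\rho}$. It agrees with ours on the end of $F'$. By Lemma~\ref{lefschetz} the two agree on all of $F'$. The identification is obtained by transport from the end, so it is locally constant in $t_0$. The piece $\rho=0$ gives the window functors.
\end{proof}

The proof relied on the following instance of the Lefschetz theorem.

\begin{lemma}\label{lefschetz}
Let $F\subset\CC^3$ be the preimage under $\exp$ of the complement of finitely many translates of two-dimensional subtori of an algebraic torus. For large $r$ the set $F\cap\{|\re\eta|>r\}$ is connected and has the same fundamental group as $F$.
\end{lemma}
\begin{proof}
Work on the torus, and apply stratified Morse theory \cite{GM} to a small perturbation of $-|\re\eta|^2$. On a flat of dimension $d$ the tangential index is at least $d$. The normal Morse data of a central arrangement of rank $3-d$ consist of cells of dimension $3-d$. So only cells of dimension $\ge3$ are attached.
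\end{proof}

\subsection{Proof of Proposition~\ref{wall}}
Identify $X(T)_\CC$ with the subspace $\eta_2=\eta_3=0$, by $\eta_1=\la\check\alpha,t\ra$. Given $\gamma$, let $\tilde\gamma$ be obtained by setting $\eta_2=\eta_3$ equal to a small positive constant. Since $\nabla$ is stable under the reflection in $\alpha$, this path lies in $\Omega_H$. So does the product of $\gamma$ with two small punctured discs. Lemma~\ref{extend} gives an equivalence
\[
\Phi:\D((X'\times Z_+^3)^{ss,\ell}/L)\to\D((X'\times Z_+^3)^{ss,\ell'}/L)
\]
which commutes with the spherical twists $m_2,m_3$ of Example~\ref{conifold}.

The sheaf $\mathcal E=\O_{\PP^1\times\PP^1}(-1,-1)$ on the last two factors is $L$-equivariant. Its Ext-algebra is an exterior algebra on two invariant classes of degree $3$. Put $\iota=-\boxtimes\mathcal E$. The thick subcategory generated by its image is
\[
\N\cong\D((X'\times Z_+)^{ss,\ell}/L)\otimes\Perf\REnd(\mathcal E).
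\]

We have $m_j\iota E\cong\iota E[-2]$. Conversely, suppose that $m_jM\cong M[-2]$ for $j=2,3$. Then $\pi_{j*}M$ is both bounded and periodic, so it is zero. The kernel of $\pi_*$ is generated by the objects $-\boxtimes\O_{\PP^1}(-1)$, as one sees from the tilting bundle $\O\oplus\O(1)$. So $M\in\N$.

Hence $\Phi$ identifies the two categories $\N$. Lemma~\ref{cancel} gives an equivalence $K$ with $\Phi\iota\cong\iota K$. By Lemma~\ref{linear}, $K$ is linear over the invariant functions on $X'\times Z_+$. We put
\[
\Psi^\alpha_\gamma=\Kn(K),
\]
for the pairing $w'$ on $\g/\mathfrak l\oplus(\g/\mathfrak l)^*$. The uniqueness of $K$ gives the compatibilities, and (2) follows from Lemma~\ref{extend}.

It remains to prove (1). Over $q_1\ne0$ the group is $T$, and $\Phi$ is the functor of Proposition~\ref{glue}. We suppress the constant factor $G_m$.

Near a $T$-fixed point of $\PP^1$, the variety $Z_+$ has coordinates $(a,b,s)$ with $\PP^1=\{b=s=0\}$. Choose opposite fixed points in the second and third copy, so that the weights are $(\alpha,-\alpha,0)$ and $(-\alpha,\alpha,0)$. Then $T$ acts trivially on the fibre of $\mathcal E$ at the chosen point. The function
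\[
w=w'+a_2b_2+a_3b_3
\]
is globally defined, and its critical locus is $X\times\AA^2$, with coordinates $s_2,s_3$. So we obtain a normalized equivalence $\Xi=\Kn(\Phi)$, linear over $X\quot T\times\AA^2$. We compute it in two places.

Where $s_2s_3\ne0$, the model is $X^\sharp$ with the path $\gamma$. So there $\Xi=\Psi_\gamma\boxtimes\mathrm{id}$.

The isomorphism $\Phi\iota\cong\iota K$ is determined by its restriction to $X^\circ$. So it is compatible with the grading used for $w$, and by Lemma~\ref{linear} it is $k[w]$-linear. Under Kn\"orrer reduction $\iota$ becomes pushforward along $s_2=s_3=0$. Hence the fibre of $\Xi$ at $s_2=s_3=0$ is $\Kn(K)$.

By Lemma~\ref{rigid}(2) we have $\Xi\cong\Kn(K)\boxtimes\mathrm{id}$ in a neighbourhood of this fibre. So $\Kn(K)$ and $\Psi_\gamma$ are locally isomorphic over $X\quot T$. By Lemma~\ref{rigid}(1) they are isomorphic. \qed

\section{Quantization}\label{sec:quant}
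\subsection{Lifting objects}
\begin{lemma}\label{effective}
Let $\C$ be a $k[[\epsilon]]$-linear category with complete $\Hom$-complexes, whose reduction modulo $\epsilon$ is $\D(\Y)$. Assume that $\operatorname{coh}\Y$ has finite homological dimension, and has an ample family of vector bundles which lift to $\C$. Then every compatible system of objects of the $\C/\epsilon^n$ comes from $\C$. The same holds for graded $k[\epsilon]$-linear categories whose $\Hom$-complexes are bounded below in the grading.
\end{lemma}
\begin{proof}
Let $K$ be the limit of the system, as a $\C$-module, and let $K_0$ be its reduction. Choose a sum $E$ of members of the family which surjects onto the top cohomology sheaf of $K_0$ and has no higher Ext's to its cohomology sheaves. The corresponding map lifts to $K$.

Repeat this with the cone. After enough steps we obtain $E'\to K$ with $E'\in\C$, whose cone $C$ has its reduction in very low degrees. By completeness $\Hom(K,C)=0$. So $K$ is a summand of $E'$.
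\end{proof}

\subsection{Quantized GIT quotients}
Put $\h^*=X(T)_\CC/X(G)_\CC$, and let $\tg\to\h^*$ be the Grothendieck--Springer family of the derived group. Put $\Y_\ell=(X\times\tg)^{ss,\ell}/G$. By (H1) this is a Deligne--Mumford stack, and it is smooth over $\h^*$.

Over the regular part of $\h^*$ it is the constant family with fibre $\Y^T_\ell$. Over the open set where no positive coroot other than $\check\alpha$ vanishes, it is the pullback of $\Y^\alpha_\ell$ along $q=\check\alpha$.

Let $D_\hbar$ be the Rees algebra of the enhanced differential operators on $G/B$; see \cite[\S2]{Dodd}. It is a graded $k[\h^*,\hbar]$-algebra which reduces to $\O_{\tg}$ modulo $\hbar$. Its fibre at $(\lambda,1)$ is $D_\lambda$, normalized so that $D_\chi$ acts on $\O(\chi)$.

Let $\mathcal A$ be the bounded derived category of coherent graded $G\times A$-equivariant $\O_X\boxtimes D_\hbar$-modules. Let $\U_\ell\subset\mathcal A$ consist of the objects whose reduction modulo $\hbar$ has unstable support. Put $\C_\ell=\mathcal A/\U_\ell$.

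\begin{lemma}\label{quot}
The category $\C_\ell$ is linear over $R[\h^*,\hbar]$. Its reduction modulo $\hbar$ is the graded $A$-equivariant version of $\D(\Y_\ell)$. In each $A$-degree its $\Hom$-complexes are perfect over $k[\h^*,\hbar]$. Over $U$ it coincides with $\mathcal A$.

Its fibre $\C_{\ell,\lambda}$ at $(\lambda,1)$ is the quotient of the derived category of coherent equivariant $\O_X\boxtimes D_\lambda$-modules by the complexes whose characteristic variety in $X\times T^*(G/B)$ is unstable.
\end{lemma}
\begin{proof}
By \cite[Theorem 2.10]{HL}, the reduction of $\mathcal A$ has a semi-orthogonal decomposition with three parts. The outer two generate the complexes with unstable support, and the middle one restricts isomorphically to the semistable locus.

By semi-orthogonality, the decomposition of the reduction of an object lifts uniquely to every order in $\hbar$. By Lemma~\ref{effective} it lifts to $\mathcal A$. By Nakayama's lemma we get a semi-orthogonal decomposition of $\mathcal A$ whose middle part is $\C_\ell$. It is linear, so it commutes with base change.

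The finiteness can be checked modulo $\hbar$. There it holds because $A$ contains the scalars and $k[\g^*]^G$ is finite over $k[\h^*]^{\mathcal W}$ for the derived group, $\mathcal W$ being the Weyl group. Objects of $\U_\ell$ vanish over $U$, again by Nakayama's lemma. The description of the fibre follows by taking Rees modules of good filtrations.
\end{proof}

\subsection{The braid group action}\label{sec:braid}
For a simple root $\alpha$ let $p:G/B\to G/P_\alpha$ be the projection. We have functors $p_*,p^*$ between $D_\hbar$-modules and modules over the analogous algebra on $G/P_\alpha$ \cite{BMR,Dodd}. Put
\[
\mathsf T_\alpha=\operatorname{cone}(p^*p_*\to\mathrm{id})[-1],\qquad\tau_\chi=\O(\chi)\otimes- .
\]
The functor $\tau_\chi$ covers the translation of $\h^*$ by $\hbar\chi$. Since $p_*p^*$ is a sum of two copies of the identity, we have $p_*\mathsf T_\alpha\cong p_*$. On objects killed by $p_*$ the functor $\mathsf T_\alpha$ is $[-1]$.

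Modulo $\hbar$, the functor $\mathsf T_\alpha$ is the flop functor for the window $\{\O,\O(1)\}$, and it is linear over $\g^*$. We normalize its grading so that it is induced by the reflection over the regular elements. By \cite{BR}, these functors and the $\tau_\chi$ satisfy the relations of the extended affine braid group.

The relations persist over $k[\hbar]$; compare \cite{Dodd}. Indeed, equivariant deformations of the identity kernel relative to $\h^*$ are governed by $H^0(T_{\tg/\h^*})^G\oplus H^1(\O_{\tg})^G$. The second summand is zero. The first is zero because $G/T$ has no invariant vector fields.

So a path $\gamma$ which avoids the root hyperplanes, and whose ends have strictly dominant real part, gives a $k[\h^*,\hbar]$-linear autoequivalence $b_\gamma$ of $\mathcal A$. It preserves each $\U_\ell$, and $b_{\gamma+2\pi i\chi}=\tau_\chi b_\gamma\tau_\chi^{-1}$.

Modulo $\hbar$, over the set where only $\check\alpha$ may vanish, crossing the hyperplanes of the other roots has no effect. So there $b_\gamma$ is the window functor of $\la\check\alpha,\gamma\ra$.

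Let $\bar\rho$ be half the sum of the positive roots. For simple $\alpha$ put
\[
m_\alpha=\tau_{\bar\rho}\mathsf T_\alpha^2\tau_{\bar\rho}^{-1}.
\]
This is $b_\gamma$ for a small loop $\gamma=\delta_\alpha$ around the hyperplane of $\alpha$ through $2\pi i\bar\rho$.

\begin{lemma}\label{eigen}
Let $\N_\ell\subset\C_{\ell,0}$ be the thick subcategory generated by the objects $\iota E=E\boxtimes\O_{G/B}$. Then
\[
\N_\ell\cong\D(X^{ss,\ell}/(G\times A))\otimes\Perf H^*(G/B),
\]
and $m_\alpha\iota E\cong\iota E[-2]$. Conversely, if $m_\alpha M\cong M[-2]$ for all simple $\alpha$, then $M\in\N_\ell$.
\end{lemma}
\begin{proof}
The set $X^{ss,\ell}\times\tg$ is semistable, and it contains all semistable points of $X\times G/B$. So morphisms between the $\iota E$ may be computed over $X^{ss,\ell}$. This is clear modulo $\hbar$, and it follows in general from Nakayama's lemma. As $\REnd_{D_0}(\O_{G/B})=H^*(G/B)$, the first assertion follows. The second holds because $p_*\O(-\bar\rho)=0$.

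For the converse, twist by $-\bar\rho$, so that $M$ is a complex of $D_{-\bar\rho}$-modules. Then $p_*M$ is bounded, and it is periodic modulo unstable modules. So it is unstable.

At this singular parameter $p_*p^*=\mathrm{id}$, where $p^*$ is now taken for the specialized algebras. Hence the cone of $p^*p_*M\to M$ is killed by $p_*$. So are its cohomology modules, since $p_*$ has amplitude one. A module killed by $p_*$ is a sum of copies of $\O(-1)$ along the fibres of $p$, so its characteristic variety is conormal to these fibres. Applying this to all simple $\alpha$, we find that the semistable part of the characteristic variety of $M$ lies in the zero section.

Twist back, and let $M'$ be a cohomology module of $M$. Let $j$ be the inclusion of $X^{ss,\ell}\times G/B$. Then $j^*M'$ is $\O$-coherent, so it is of the form $E\boxtimes\O_{G/B}$. The image of $M'\to j_*j^*M'$ is again of this form, and the kernel is unstable. Thus $M'\in\N_\ell$.
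\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
If $G$ is a torus, Theorem~\ref{main} is contained in Proposition~\ref{glue}. So assume it is not. Choose $\lambda_0,\mu$ in the root lattice, with $\mu$ strictly dominant, such that at most one positive coroot vanishes on $a\lambda_0+b\mu$ for each $(a,b)\ne(0,0)$. Put
\[
\Pi=X(G)_\CC+\CC\mu,\qquad\Gamma=X(T)\cap\Pi .
\]

\subsection{Choice of a path}
\begin{lemma}\label{path}
There are a translate $S$ of $\Pi$ and base points $t_\ell,t_{\ell'}\in S$ with the following property. For every integer $N$ there exist a path $\gamma$ in $S\cap\Omega$ from $t_\ell$ to $t_{\ell'}$ and, for each simple $\alpha$, loops $\nu_\alpha,\nu'_\alpha$ in $S\cap\Omega$ such that:
\begin{enumerate}
\item $\nu_\alpha$ is based at $t_\ell$ and stays near $\ell$, while $\nu'_\alpha$ is based at $t_{\ell'}$ and stays near $\ell'$;
\item $\gamma\nu_\alpha$ is homotopic to $\nu'_\alpha\gamma$ in $S\cap\Omega$;
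\item $b_{\nu_\alpha}=b_{\nu'_\alpha}=\tau_{N\lambda_0}m_\alpha\tau_{N\lambda_0}^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $C$ the points $2\pi i\bar\rho+C\ell$ and $2\pi i\bar\rho+C\ell'$ lie outside $\nabla$. So they can be joined by a path $\gamma_0$ in $2\pi i\bar\rho+X(G)_\CC$ which avoids $\nabla$.

Let $\mathbb B$ be a small ball around $0$ in the complex span of the roots. Let $\mathbb B^\circ$ be the complement of the root hyperplanes in it. Then $\gamma_0+\mathbb B^\circ\subset\Omega$. Take $z$ small and general, and put $S=2\pi i\bar\rho+z+\Pi$.

By Zariski's theorem the fundamental group of $(z+\CC\mu)\cap\mathbb B^\circ$ surjects onto that of $\mathbb B^\circ$. So each $\delta_\alpha$ is represented by a loop in this line. Its product with $\gamma_0$ proves the lemma for $N=0$.

For general $N$, consider the projection from $\Omega/2\pi iX(T)$ to the quotient torus by $\Pi$. It is algebraic, so it is a locally trivial fibration over a dense Zariski open set \cite{Ver}. The same holds for the complement of the root hyperplanes alone. We may assume that $S$ lies over the intersection of these two open sets.

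Move $S$ to $S-2\pi iN\lambda_0$ along a path over this intersection, with bounded real part. Carry the loops along in the punctured lines near $\ell$ and $\ell'$, keeping the real parts of the base points dominant. This does not change their braids. The pulled back fibration is trivial, so in the final fibre there is again a path which intertwines the two families of loops.

Now translate everything by $2\pi iN\lambda_0$. This preserves $\Omega$, brings us back to $S$, and conjugates the braids by $\tau_{N\lambda_0}$.
\end{proof}

The path $\gamma$ depends on $N$, but $S$ does not. Let $\mathcal P$ be the fundamental groupoid of the variety $(S\cap\Omega)/2\pi i\Gamma$, with the two base points $t_\ell,t_{\ell'}$. It is finitely presented.

\subsection{A pencil of quantizations}
We base change the graded categories $\C_\ell$ to $\PP^1\times\AA^1$ along
\[
([a:b],\epsilon)\mapsto(a\lambda_0+b\mu,\ \hbar=\epsilon a),
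\]
and denote the result by $\widetilde\C_\ell$. If $\chi\in\Gamma$ is congruent to $r\mu$ modulo $X(G)_\CC$, then $\tau_\chi$ acts on $\widetilde\C_\ell$, covering $b\mapsto b+r\epsilon a$. The fibre at $([1:0],1/N)$ is $\C_{\ell,N\lambda_0}$.

\begin{proposition}\label{action}
For all but finitely many $N$, each path $\gamma$ in $S\cap\Omega$ between the points $t_\ell,t_{\ell'}$ gives an equivalence between the corresponding categories $\C_{\ell,N\lambda_0}$, $\C_{\ell',N\lambda_0}$. These equivalences are $A$-equivariant, commute with the action of $R$, and are compatible with homotopy and composition. A loop which stays near $\ell$ or near $\ell'$ acts as $b_\gamma$.
\end{proposition}
\begin{proof}
We also allow paths between the translates of the base points by $2\pi i\Gamma$.

\emph{The fibre $\epsilon=0$.} Here $\widetilde\C_\ell$ is the $A$-equivariant derived category of a smooth family $\Y^{\PP}_\ell\to\PP^1$. By the choice of $\lambda_0$ and $\mu$, this family is locally a pullback of some $\Y^\alpha_\ell$.

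By Proposition~\ref{wall} and \S\ref{sec:braid}, the pullbacks of the $\Psi^\alpha_\gamma$ extend $b_\gamma|_U$, and they agree on overlaps. By Lemma~\ref{rigid}(1) they glue to a $\PP^1$-linear equivalence $K_\gamma$ extending $b_\gamma|_U$. Its kernel is a coherent complex on $(\Y^\PP_\ell\times_{\PP^1}\Y^\PP_{\ell'})/A$.

\emph{Formal deformation.} Over $U$ the kernel $K_\gamma$ has a given deformation in $\epsilon$, namely $b_\gamma$. By (H2) and \eqref{hartogs}, restriction to $U$ is bijective on $\Ext^0$ and $\Ext^1$, and injective on $\Ext^2$. So $K_\gamma$, together with its isomorphism with $b_\gamma$ over $U$, lifts uniquely to every order in $\epsilon$.

By Lemma~\ref{quot}, the category of $A$-equivariant kernels has $\Hom$-complexes which are perfect over $k[\epsilon]$. Representations of $G$ tensored with line bundles give an ample family which lifts. So by Lemma~\ref{effective} we obtain a perfect kernel $\widehat K_\gamma$ over $k[[\epsilon]]$.

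By uniqueness the $\widehat K_\gamma$ are compatible with homotopy and composition, and
\[
\widehat K_{\gamma+2\pi i\chi}\cong\tau_\chi\widehat K_\gamma\tau_\chi^{-1}\qquad(\chi\in\Gamma).
\]
For the same reason $\widehat K_\gamma\cong b_\gamma$ if $\gamma$ stays near $\ell$ or near $\ell'$. The two actions of $R$ on $\widehat K_\gamma$ agree, since they do so over $U$. If $\gamma$ starts at a base point and ends at the translate of a base point by $2\pi i\chi$, we attach $\tau_\chi^{-1}\widehat K_\gamma$ to it. This is a representation of $\mathcal P$.

\emph{Specialization.} Choose a finite presentation of $\mathcal P$. Include among the generators the inverses, and finitely many generators for the images of the regions near $\ell$ and near $\ell'$. Choose also finitely many homogeneous generators of $R$.

The assertions above then involve finitely many perfect kernels, morphisms between them, and identities. Invertibility of these morphisms is tested on finitely many generators of the categories. So everything is defined over a finitely generated $k[\epsilon]$-subalgebra of $k[[\epsilon]]$.

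The spectrum of this subalgebra dominates $\AA^1$. It therefore has a point over $\epsilon=1/N$ for all but finitely many $N$. Specialize to such a point. The functors attached to paths between $t_\ell$ and $t_{\ell'}$ themselves are $\PP^1$-linear, so we may restrict them to $[1:0]$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{main}]
Choose $N$ as in Proposition~\ref{action}, and then choose $\gamma$ as in Lemma~\ref{path}. Conjugating the functor of $\gamma$ by $\tau_{N\lambda_0}$ gives an equivalence
\[
\Phi:\C_{\ell,0}\to\C_{\ell',0}.
\]
By Lemma~\ref{path} it commutes with $m_\alpha$ for every simple root $\alpha$. By Lemma~\ref{eigen}, applied to $\Phi$ and to its inverse, it restricts to an equivalence $\N_\ell\cong\N_{\ell'}$.

Since $H^1(G/B)=0$, Lemma~\ref{cancel} yields an $A$-equivariant equivalence
\[
K:\D(X^{ss,\ell}/G)\to\D(X^{ss,\ell'}/G).
\]
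It commutes with the action of $R$, so it is $R$-linear by Lemma~\ref{linear}. This proves the theorem under (H1) and (H2), and hence in general by \S\ref{sec:kn}.
\end{proof}

\end{document}
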